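\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\AW}{AW}

\title{The complexity of computing homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{55Q05, 55P35, 57T30, 68Q17}
\keywords{homotopy groups, bar and cobar constructions, iterated loop spaces, polynomial space}

\begin{document}

\begin{abstract}
We prove that the $n$-th homotopy group of a simply connected simplicial complex with $N$ simplices can be computed in time $N^{n^{O(1)}}$, that its localization at any prime can be computed in polynomial space, and that computing its rank is PSPACE-complete. Here $n$ is part of the input. The upper bounds also hold for the homology of iterated loop spaces. They come from applying the perturbation lemma to a whole Postnikov tower at once. The lower bound comes from a word problem contained in the cobar construction.
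\end{abstract}

\maketitle

\section{Introduction}

F. Adams introduced the cobar construction in 1956 as a tool for calculation: it produces the homology of the based loop space of a simply connected space $X$ from the chains on $X$ \cite{Ad56}. Being able to repeat this passage would yield the homotopy groups, since $\pi_n(X)\cong H_1(\Omega_0^{n-1}X)$, where $\Omega_0^kX$ is the base component of the $k$-fold loop space. Rivera and Zeinalian showed that Adams' theorem needs no hypothesis on the fundamental group \cite{RiZe18}, \cite{Ri22}. In that generality the cobar construction contains the group ring of $\pi_1(X)$, and with it an unsolvable word problem. For simply connected finite complexes, on the other hand, the homotopy groups are computable by a theorem of E. H. Brown \cite{Br57}, and Rubio and Sergeraert made the iteration of the cobar construction effective \cite{RuSe02}. This leaves the question of how hard the computation is.
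\medskip

In 1989, Anick proved that computing the rank of $\pi_n(X)$ is \#P-hard \cite{An89}. In 2014, \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner gave a polynomial time algorithm for $\pi_n(X)$ for each \emph{fixed} $n$ \cite{CKMVW14}, and Matou\v{s}ek showed that the problem is W[1]-hard in the parameter $n$ \cite{Ma13}. To our knowledge, no singly exponential bound in $n$ has been available, even for spheres. For example, Curtis' theorem \cite{Cu65} reduces the problem to a simplicial nilpotent group, but its class is about $2^n$ and its ranks are doubly exponential. In this article we prove such a bound and determine the complexity of the problem at each prime.
\medskip

The input is a finite simplicial complex $X$, given as a list of its $N\geq 2$ simplices and promised to be simply connected, together with an integer $n\geq 2$ written in unary. Computing a group means giving its decomposition into cyclic groups. Space means work space, so the input and the output are not counted. Our main result is proven in section 3.

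\begin{theorem}\label{main}
There is an absolute constant $c$ such that the following hold.
\begin{enumerate}
\item The group $\pi_n(X)$ can be computed in time $N^{n^c}$.
\item Given also a prime $p$, the module $\pi_n(X)\otimes\Z_{(p)}$ can be computed in space $(n+\log N+\log p)^c$.
\item Computing the rank of $\pi_n(X)$ is PSPACE-complete under polynomial time Turing reductions, even for $X$ of dimension $4$.
\end{enumerate}
Statements (1) and (2) also hold with $H_m(\Omega^k_0X;\Z)$ in place of $\pi_n(X)$, whenever $k\geq1$ and $m+k\leq n$.
\end{theorem}

In particular, the groups $\pi_n(S^k)$ and the $n$-th stable stem can be computed in time $2^{n^{O(1)}}$.
\medskip

The usual algorithms simplify the chains on a Postnikov tower one stage at a time. Each stage calls the chain homotopy of the previous stage repeatedly, so a direct estimate multiplies the exponent of the running time at every stage. We instead regard the whole tower as a single perturbation of a product of Eilenberg--Mac Lane spaces. A weighted sum of all the Serre filtrations shows that the perturbation series stops after polynomially many steps (Theorem \ref{nil}). Since each coordinate of the tower is twisted only by earlier ones, the series can then be evaluated by a recursion of polynomial depth (Proposition \ref{eval}). The Eilenberg--Mac Lane spaces themselves need a separate argument (Proposition \ref{EM}).
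\medskip

The use of chain contractions to compute with infinite simplicial sets is the method of effective homology \cite{RuSe02}, \cite{Re96}, and our Postnikov induction follows the outline of \cite{Br57} and \cite{CKMVW14}. Perturbation theory was applied to iterated fibrations in \cite{LaSt87}. A contraction for $K(\Z,1)$ which is polynomial in each fixed degree was first obtained, by a different method, in \cite{KMS13}. For the lower bound, the passage from algebras to $4$-dimensional complexes goes back to Lemaire, Roos, Jacobsson and Anick \cite{Le74}, \cite{Ro79}, \cite{Ja82}, \cite{An89}. We combine it with the classical simulation of a deterministic machine by symmetric rewriting, as in \cite{LePa82}.

\section{Preliminaries}

Chains $C(-)$ and cochains are normalized and integral unless we say otherwise, and $\partial^*$ denotes precomposition with $\partial$. Tensor products follow the Koszul sign rule. The symbol $\poly$ stands for a polynomial whose degree and coefficients are absolute constants.

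\subsection{Contractions}
A \textit{contraction} $(f,g,h):C\Rightarrow E$ consists of chain maps $f:C\to E$ and $g:E\to C$ and a map $h:C\to C$ of degree $1$ such that
$$fg=1,\qquad 1-gf=\partial h+h\partial,\qquad fh=0,\quad hg=0,\quad hh=0.$$
The last three \textit{side conditions} can always be arranged by replacing $h$ with $h_1\partial h_1$, where $h_1=(1-gf)h(1-gf)$ \cite{LaSt87}. Two contractions compose to $(f_2f_1,\,g_1g_2,\,h_1+g_1h_2f_1)$. A contraction may be tensored with a complex, and its $M$-th tensor power is a contraction with homotopy $\sum_\alpha (gf)^{\otimes(\alpha-1)}\otimes h\otimes1^{\otimes(M-\alpha)}$.

\begin{proposition}[Perturbation lemma \cite{Sh62}, \cite{Gu72}]\label{BPL}
Let $(f,g,h):(C,\partial)\Rightarrow(E,\partial_E)$ be a contraction. Suppose $\partial+\delta$ is another differential on $C$ and $h\delta$ is nilpotent in each degree. Then
$$f'=f\sum_{k\geq0}(-\delta h)^k,\qquad g'=\sum_{k\geq0}(-h\delta)^kg,\qquad h'=\sum_{k\geq0}(-h\delta)^kh$$
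form a contraction $(C,\partial+\delta)\Rightarrow(E,\partial')$, where $\partial'=\partial_E+f'\delta g$.
\end{proposition}

\subsection{The Eilenberg--Zilber contraction and bar constructions}\label{EZ}
For a simplicial abelian group $Y$, let $q:Y\to \mathsf NY$ be the quotient by the degenerate elements. It has a natural chain section $\iota$, induced in degree $m$ by a signed sum of $2^m$ simplicial operators. For an $M$-fold simplicial abelian group $Y$, the Alexander--Whitney and shuffle maps satisfy $\AW\nabla=1$ on normalized complexes \cite{EM53}, and they are part of a natural contraction
$$(\AW,\nabla,\phi):\mathsf N(\operatorname{diag}Y)\Rightarrow\operatorname{Tot}\mathsf NY.$$
We will need the size of $\phi$ to be polynomial in $M$. On unnormalized chains, put $\phi=0$ in degree $0$, define it on the diagonal $m$-simplex $z$ of $(\Delta^m)^M$ by
\begin{equation}\label{cone}
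\phi(z)=z_0*(z-\nabla\AW z-\phi\,\partial z),
\end{equation}
and extend by naturality. Here $z_0*$ is the cone from the first vertex of $z$. The chain $\nabla\AW z$ has $M^m$ terms, so the number $t_m$ of terms of $\phi(z)$ satisfies $t_m\leq1+M^m+(m+1)t_{m-1}$. Now pass to $q\phi\iota$ and arrange the side conditions. In degree $m$, each of the three maps is then a signed sum of at most $(2M)^{\poly(m)}$ multisimplicial operators. Any component of any term is obtained by unwinding at most $m$ steps of each occurrence of \eqref{cone}. The same formulas apply to multisimplicial chain complexes.

Let $A$ be an augmented commutative dg ring. For a finite pointed set $S$, put $\LL(S,A)=A^{\otimes(S\setminus *)}$. A pointed map acts by multiplying along its fibers and applying the augmentation over the base point. For a pointed simplicial set $S$, we also write $\LL(S,A)$ for the total complex of the normalization of $[m]\mapsto\LL(S_m,A)$; this is the Loday construction \cite{Pi00}. With $S^1=\Delta^1/\partial\Delta^1$, the complex $BA=\LL(S^1,A)$ is the \textit{bar construction}. It is a commutative dg ring under the shuffle product.

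Let $\Lambda$ be the exterior algebra on a generator $e$ of degree $1$. The iterated bar construction $B^{j-1}\Lambda$ has a basis of nested words. In degree $d>0$ these correspond to the planar rooted trees with $d$ edges and all leaves at height $j$. So its rank in degree $d$ is at most $4^d$, and is zero for $0<d<j$.

\subsection{Principal fibrations}\label{fib}
Let $I_m$ be the group of reduced $0$-chains of $\Delta^m$, with basis $[t]-[t-1]$ for $1\leq t\leq m$. For $j\geq1$ define a simplicial abelian group by
$$K(R,j)_m=\operatorname{Hom}(I_m^{\otimes j},\Z^R).$$
An $m$-simplex is thus an array of $Rm^j$ integers. This is the reduced free abelian group on $S^{(j)}=\{1,\dots,R\}_+\wedge(S^1)^{\wedge j}$, so it is an Eilenberg--Mac Lane space of type $(\Z^R,j)$. Each $x\in K(R,j)_m$ determines a cocycle
$$\bar x(v_0,\dots,v_j)=x\big([v_1]-[v_0],\dots,[v_j]-[v_{j-1}]\big)$$
on $\Delta^m$. Cocycles on $\Delta^m$ are freely determined by their values on the faces containing $0$, so $x\mapsto\bar x$ restricts to an isomorphism on the alternating forms. In this way we regard the standard model $Z^j(\Delta^\bullet;\Z^R)$ as a retract of $K(R,j)$. The retraction is a weak equivalence.

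Let $P$ be a simplicial set and $\kappa\in Z^{j+1}(P;\Z^R)$. The principal fibration classified by $\kappa$ has as $m$-simplices the pairs $(\sigma,y)$ with $\sigma\in P_m$, $y\in C^j(\Delta^m;\Z^R)$ and $\partial^*y=\sigma^*\kappa$ \cite{May67}. Replace $y$ with the cocycle $x=y-(\sigma^*\kappa)(0,-)$. In the coordinates $(\sigma,x)$ all faces and degeneracies act componentwise, except that $d_0(\sigma,x)=(d_0\sigma,d_0x+\tau(\sigma))$, where
\begin{equation}\label{tau}
\tau(\sigma)(v_0,\dots,v_j)=(\sigma^*\kappa)(0,v_0+1,\dots,v_j+1)-(\sigma^*\kappa)(1,v_0+1,\dots,v_j+1).
\end{equation}
Note that
\begin{equation}\label{taudeg}
\tau(s_0\sigma)=0,\qquad\tau(s_{t+1}\sigma)=s_t\tau(\sigma).
\end{equation}
Allowing $x$ to range over all of $K(R,j)$ gives an equivalent fibration $P\times_\tau K(R,j)\to P$. Its total space carries the \textit{tautological cochain}, which sends a $j$-simplex $(\sigma,x)$ to $\bar x(0,\dots,j)$ and has coboundary $\kappa$. A map $\varphi:X\to P$ and a cochain $\eta$ with $\partial^*\eta=\varphi^*\kappa$ determine a lift of $\varphi$, along which the tautological cochain pulls back to $\eta$. Its new coordinate on a simplex $\sigma$ of $X$ is
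\begin{equation}\label{lift}
\sigma^*\eta-(\sigma^*\partial^*\eta)(0,-).
\end{equation}

\subsection{Cheap computations}\label{cheap}
We only compute in degrees $O(n)$. Let $T\geq2$ be a size parameter. A computation is \textit{cheap} if it can be done in time $T^{\poly(n)}$ and also, possibly by another algorithm, in space $\poly(n,\log T)$.

We will use the following standard principle. Suppose strings of size $T^{\poly(n)}$ are attached to the vertices of an explicit directed acyclic graph with $T^{\poly(n)}$ vertices and depth $\poly(n)$. If one cheap procedure computes each string from those of its predecessors, then all the strings can be computed cheaply. For the time bound, compute and store them in order. For the space bound, recompute each bit recursively whenever it is needed.

The \textit{length} of an array of integers is the largest number of binary digits of an entry. Our complexes have bases whose elements are coded by arrays with $T^{\poly(n)}$ entries. A linear map is \textit{cheap} if its value on a basis element of length $L\leq T$ can be cheaply listed as a sum of terms $c\cdot b$, with $c\in\Z$ and $b$ a basis element, such that
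\begin{equation}\label{len}
\operatorname{length}(b)\leq L+\poly(n)\log T,\qquad\operatorname{length}(c)\leq\poly(n)(L+\log T).
\end{equation}
The map itself is not allowed to depend on $T$, and these bounds must hold for every larger $T$ as well. Working term by term, we see that sums of $T^{\poly(n)}$ uniformly cheap maps are cheap, and so are composites of $\poly(n)$ of them.

\begin{remark}
Each use of these closure properties enlarges the polynomials, so they can be nested only a bounded number of times. In particular, they cannot be used in an induction over the stages of a Postnikov tower.
\end{remark}

\section{Proof of the main theorem}

We construct contractions first for Eilenberg--Mac Lane spaces and then for towers. We then build the Postnikov tower of $X$, prove the lower bound, and deduce Theorem \ref{main}.

The $m$-simplices of $K(1,1)$ are the bar symbols $[a_1|\cdots|a_m]$ with $a_t\in\Z$. Let $g:\Lambda\to C(K(1,1))$ be the map of commutative dg rings with $g(e)=[1]$.

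\begin{proposition}\label{circle}
The map $g$ is part of a cheap contraction $C(K(1,1))\Rightarrow\Lambda$.
\end{proposition}

\begin{proof}
Let $f$ be the identity in degree $0$, let $f[a]=ae$, and let $f=0$ in higher degrees. Write $K(1,1)=\mathcal E/\Z$, where $\mathcal E_m=\Z^{m+1}$ and $\Z$ acts by translation. The $a_t$ are the differences of consecutive vertices. The \textit{diameter} of a simplex is that of its vertex set.

The map $gf$ lifts to the equivariant chain map of $C(\mathcal E)$ which fixes vertices, sends an edge to the signed sum of the unit edges between its endpoints, and vanishes in higher degrees. Using this lift in place of $\nabla\AW$ in \eqref{cone} gives $h_0$ with $1-gf=\partial h_0+h_0\partial$. On $m$-simplices of diameter at most $m$, the map $h_0$ has $2^{\poly(m)}$ terms and is cheap. We reduce to such simplices by subdivision.

Let $\Delta:\mathcal E\to\mathcal E\times\mathcal E$ be the diagonal, and let $\mu:\mathcal E\times\mathcal E\to\mathcal E$ be given on vertices by $\mu(x,y)=\lfloor(x+y)/2\rfloor$. Both are equivariant and $\mu\Delta=1$. Hence $\Sd=\mu\nabla\AW\Delta$ and $\Psi=\mu\phi\Delta$ descend to $C(K(1,1))$ and satisfy $1-\Sd=\partial\Psi+\Psi\partial$. Neither increases diameters. In each of the $2^m$ terms of $\Sd[a_1|\cdots|a_m]$, the entries are the numbers $a_t/2$ in some order, each rounded up or down. In each term of $\Sd^k[a_1|\cdots|a_m]$ they are therefore the rounded numbers $a_t/2^k$. So at most $m!\,2^m$ distinct simplices occur, whatever the value of $k$. Their coefficients are at most $2^{mk}$ in absolute value, and are found by multiplying $k$ matrices of size at most $m!\,2^m$. For the space bound, multiply along a balanced binary tree.

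We now argue as in the proof of the small simplices theorem. For a nondegenerate $m$-simplex $\sigma$, let $k(\sigma)\geq0$ be least such that the diameter of $\sigma$ is at most $2^{k(\sigma)}$. Put
$$\overline\Psi\sigma=\sum_{k<k(\sigma)}\Psi\Sd^k\sigma,\qquad\Theta=1-\partial\overline\Psi-\overline\Psi\partial.$$
Then
$$\Theta\sigma=\Sd^{k(\sigma)}\sigma+\sum_{t}(-1)^t\sum_{k(d_t\sigma)\leq k<k(\sigma)}\Psi\Sd^kd_t\sigma,$$
and every simplex on the right has diameter at most $m$. We have $f\Theta=f$, because $f$ vanishes above degree $1$ and $\partial$ vanishes in degrees at most $1$. Hence $h=\overline\Psi+h_0\Theta$ satisfies $1-gf=\partial h+h\partial$. If $\sigma$ has length $L$ then $k(\sigma)\leq L+m$, so $h$ is cheap. Finally, arrange the side conditions.
\end{proof}

The existence of a contraction onto an iterated bar construction is due to Eilenberg and Mac Lane \cite{EM53}. To control its cost, we pass through complexes whose differentials are all explicit, so that no perturbation series is nested inside another.

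\begin{proposition}\label{EM}
For $R\leq T$ and $1\leq j\leq n+1$ there is a cheap contraction
$$C(K(R,j))\Rightarrow(B^{j-1}\Lambda)^{\otimes R}.$$
\end{proposition}

\begin{proof}
We begin with an observation. Let $g:Y'\to Y$ be a map of simplicial nonnegatively graded chain complexes. Suppose that each $g_m$ is part of a contraction $(f_m,g_m,h_m)$, where $f_m$ and $h_m$ need not commute with simplicial operators. Since $g$ commutes with $q$ and $\iota$, the maps $qf_m\iota$ and $qh_m\iota$ give, after arranging the side conditions, a contraction $\mathsf N_mY\Rightarrow\mathsf N_mY'$ for the internal differentials. Regard the simplicial differential $\delta$ as a perturbation. It lowers $m$, so $(h\delta)^{d+1}=0$ in total degree $d$. Moreover $h\delta g=hg\delta=0$, so the differential given by Proposition \ref{BPL} is $\partial+f\delta g=\partial+\delta$. We obtain a contraction $\operatorname{Tot}\mathsf NY\Rightarrow\operatorname{Tot}\mathsf NY'$ between the usual total complexes. It is cheap if the levelwise contractions, the internal differentials and the simplicial operators are cheap.

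For a pointed simplicial set $S$ with finitely many simplices in each degree, this gives a contraction
\begin{equation}\label{step}
\LL(S\wedge S^1,A)\Rightarrow\LL(S,BA).
\end{equation}
Indeed, the left side comes from the diagonal of $Y_{m,l}=\LL(S_m\wedge S^1_l,A)$, so it contracts onto $\operatorname{Tot}\mathsf NY$. For fixed $m$, the object $Y_{m,\bullet}$ is the diagonal of the $M$-th external tensor power of $\LL(S^1_\bullet,A)$, where $M=|S_m|-1$. By section \ref{EZ}, its normalized total complex contracts onto $(BA)^{\otimes M}=\LL(S_m,BA)$. The inclusion of this contraction is $\nabla$. It is natural in the pointed set $S_m$, because $\nabla$ is associative, commutative and unital and defines the product of $BA$. So the observation applies.

Let $A_0$ be the group ring of $\Z$. Then $C(K(R,j))=\LL(S^{(j)},A_0)$ and $BA_0=C(K(1,1))$. Consider the composite
$$\LL(S^{(j)},A_0)\Rightarrow\LL(S^{(j-1)},BA_0)\Rightarrow\LL(S^{(j-1)},\Lambda)\Rightarrow\LL(S^{(j-2)},B\Lambda)\Rightarrow\cdots\Rightarrow\LL(S^{(0)},B^{j-1}\Lambda).$$
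The second arrow comes from the observation and the tensor powers of Proposition \ref{circle}. The others are instances of \eqref{step}. The last complex is $(B^{j-1}\Lambda)^{\otimes R}$.

In degrees $O(n)$ we have $M\leq R\cdot O(n)^j\leq T^{\poly(n)}$, so the formulas of section \ref{EZ} have $T^{\poly(n)}$ terms. Over $A_0$, a multisimplicial operator only adds and deletes entries of an array and inserts zeros. All the other algebras are connected, so a basis tensor has only $O(n)$ factors different from $1$. Their products and differentials are explicit signed sums of $2^{\poly(n)}$ words. For the same reason, the tensor powers of Proposition \ref{circle} are cheap. Thus the $j+1$ arrows are cheap, with common bounds, and so is their composite.
\end{proof}

By a \textit{tower} we mean a sequence of simplicial sets $P_0=*$ and $P_a=P_{a-1}\times_{\tau_a}K_a$, for $1\leq a\leq r\leq2n$, classified by cocycles $\kappa_a$ as in section \ref{fib}, where
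$$K_a=K(R_a,j_a),\qquad a/2\leq j_a\leq n+1.$$
A simplex of $P_r$ is a tuple $x=(x_1,\dots,x_r)$, and we write $x_{\leq b}=(x_1,\dots,x_b)$. Let $(f_a,g_a,h_a):C(K_a)\Rightarrow E_a$ be given by Proposition \ref{EM}. Put $E=E_1\otimes\cdots\otimes E_r$ and
$$\mathcal T_c=C(K_1\times\cdots\times K_c)\otimes E_{c+1}\otimes\cdots\otimes E_r.$$
The two-fold Eilenberg--Zilber contraction followed by $(f_c,g_c,h_c)$ gives $(F_c,G_c,H_c):\mathcal T_c\Rightarrow\mathcal T_{c-1}$. The composite $(F,G,H):\mathcal T_r\Rightarrow E$ has homotopy
$$H=\sum_{c=1}^rH^{(c)},\qquad H^{(c)}=G_r\cdots G_{c+1}H_cF_{c+1}\cdots F_r.$$
None of these maps depends on the $\kappa_a$. The complex $C(P_r)$ is $\mathcal T_r$ with its differential perturbed by the difference $\delta$ between the twisted and the untwisted zeroth face.

\begin{theorem}\label{nil}
For any tower, $(H\delta)^k=0$ in degree $m$ whenever $k>mr^2$.
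\end{theorem}

\begin{proof}
Call $t\in\{0,\dots,m-1\}$ a \textit{jump} of an $m$-simplex $z$ if $z$ is not in the image of $s_t$. The number of jumps is the dimension of the nondegenerate simplex of which $z$ is a degeneracy, so simplicial operators do not increase it. For a basis element $z\otimes e_{c+1}\otimes\cdots\otimes e_r$ of $\mathcal T_c$ define
$$p_b=\begin{cases}\text{the number of jumps of }z_{\leq b}&\text{if }b\leq c,\\ |z|+|e_{c+1}|+\cdots+|e_b|&\text{if }b\geq c.\end{cases}$$
The two definitions agree for $b=c$, since $z$ is nondegenerate. When we say that a map lowers or raises $p_b$, we refer to all the basis elements which occur in its value.

The maps $F_c$, $G_c$ and $H_c$ act on the first $c-1$ coordinates by common simplicial operators. Hence $F_c$ and $G_c$ raise no $p_b$. The map $H_c$ does not raise $p_b$ for $b<c$, and raises it by at most $1$ for $b\geq c$.

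Let $d^{(a)}$ be the zeroth face twisted only in the coordinates $1,\dots,a$, and put $\delta_a=d^{(a)}-d^{(a-1)}$. By \eqref{taudeg}, $\delta_a$ is defined on normalized chains. Since $\tau_1=0$, we have $\delta=\sum_{a\geq2}\delta_a$. We need two facts about these maps.
\medskip

\noindent\textit{Claim 1:} The map $\delta_a$ raises no $p_b$, and lowers $p_b$ by at least $1$ for $b\geq a-1$.
\medskip

\noindent\text{\textit{Claim 2:}} The map $F_a\cdots F_r\delta_a$ lowers $p_{a-1}$ by at least $j_a+1$.
\medskip

\noindent\textit{Proof of Claim 1:} By \eqref{taudeg}, if $t\geq1$ is not a jump of $x_{\leq b}$, then $t-1$ is not a jump of the first $b$ coordinates of $d^{(a)}x$ or of $d^{(a-1)}x$. If $\delta_ax\neq0$ then $\tau_a(x_{\leq a-1})\neq0$. So $0$ is a jump of $x_{\leq a-1}$, and hence of $x_{\leq b}$ for every $b\geq a-1$. This jump is lost. \hfill$\Box$
\medskip

\noindent\textit{Proof of Claim 2:} Each term of $F_a\cdots F_r$ restricts the first $a-1$ coordinates to a front face $[0,\dots,k]$, the $a$-th coordinate to a face $[k,\dots,k']$, and the remaining coordinates to later faces. The simplices $d^{(a)}x$ and $d^{(a-1)}x$ differ only in the $a$-th coordinate, where they differ by $\tau_a(x_{\leq a-1})$. Their two contributions therefore cancel, unless
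$$\tau_a(x_{\leq a-1})(v_0,\dots,v_{j_a})\neq0\quad\text{for some }k\leq v_0<\cdots<v_{j_a}\leq k'.$$
Since $\kappa_a$ is normalized, \eqref{tau} shows in that case that $x_{\leq a-1}$ has a jump in each interval $[v_s+1,v_{s+1}]$. This gives $j_a$ jumps greater than $k$, in addition to the jump at $0$. The jumps of the front face all come from jumps of $x_{\leq a-1}$ in $[1,k]$, and the claim follows. \hfill$\Box$
\medskip

Consider the weighted sum $\Phi=\sum_{b=1}^rb\,p_b$. If $c\geq a$, Claim 1 shows that $H^{(c)}\delta_a$ raises no $p_b$ and lowers $p_{a-1}$, so it lowers $\Phi$. If $c<a$, then $H^{(c)}$ begins with $F_a\cdots F_r$. In this case $H^{(c)}\delta_a$ does not raise $p_b$ for $b\geq a$, lowers $p_{a-1}$ by at least $j_a$, and raises each $p_b$ with $b\leq a-2$ by at most $1$. The change in $\Phi$ is at most
$$\frac{(a-2)(a-1)}2-(a-1)j_a<0.$$
Thus $H\delta$ always lowers $\Phi$. In degree $m$, the function $\Phi$ takes integer values between $0$ and $mr^2$.
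\end{proof}

Proposition \ref{BPL} now gives a contraction $C(P_r)\Rightarrow(E,\partial')$, whose projection we denote by $F'$. Let $F'_b$ be the corresponding projection for $P_b$. We say that a tower is \textit{presented} if for each $a\geq2$ we are given an index $b<a$ and integer matrices $\lambda_a$ and $\mu_a$ such that
\begin{equation}\label{pres}
\kappa_a(x)=\lambda_aF'_b(x_{\leq b})+\mu_ax_{a-1}.
\end{equation}

\begin{proposition}\label{eval}
Consider a presented tower with all $R_a\leq N^{\poly(n)}$, and a simplex $x$ of dimension at most $n+2$. Suppose that $x$ and all $\lambda_a$ and $\mu_a$ have length at most $L$. Then $F'(x)$, and the matrices of $\partial'$ in degrees at most $n+2$, have length at most $2^{\poly(n)}(L+\log N)$. They can be computed cheaply with $T=(NL)^{\poly(n)}$.
\end{proposition}

\begin{proof}
Suppose for now that $T$ bounds the $R_a$ and the lengths of all integers that arise. We compute with unnormalized representatives, which is harmless because all the maps involved preserve degenerate chains.

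The maps $F_c$, $G_c$ and $H_c$ are signed sums of operators which act on each coordinate separately, through simplicial operators and the maps $f_c,g_c,h_c$. Split each of these last three into the maps returning its first term, its second term, and so on. When there is no such term, return a dummy element with coefficient $0$. We obtain operators of the form
\begin{equation}\label{letter}
(x_1,\dots,x_b)\mapsto\pm c_1(x_1)\cdots c_b(x_b)\cdot(U_1x_1,\dots,U_bx_b),
\end{equation}
where each coordinate is a simplex of $K_a$ or a basis element of $E_a$. Each pair $(c_a,U_a)$ is cheap and satisfies \eqref{len}. The untwisted faces also have this form. By a \textit{letter} we mean one of these operators for one of the towers $P_b$, or the twisted zeroth face of one of the $P_b$. There are $T^{\poly(n)}$ letters.

By Theorem \ref{nil}, there is $\ell=\poly(n)$ such that $F'\delta G$ and every $F'_b$, even when preceded by a face operator, is a signed sum of words of at most $\ell$ letters. By \eqref{tau} and \eqref{pres}, $\tau_a(x_{\leq a-1})$ is therefore determined by the results of applying words of at most $\ell$ letters to coordinates with index \emph{less than} $a$.

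Fix the input tuple. For a composable word $w$ whose letters all act on the $a$-th coordinate, let $x_a(w)$ be that coordinate after $w$ has been applied, ignoring coefficients. Form a graph whose vertices are the pairs $(a,w)$ with $|w|\leq(r-a+1)\ell$. It has $T^{\poly(n)}$ vertices. For nonempty $w$, let $w^-$ be $w$ without its last letter. There are two cases.
\begin{itemize}
\item If the last letter has the form \eqref{letter}, then $x_a(w)=U_ax_a(w^-)$. This depends on no other coordinate.
\item If it is a twisted face, then $x_a(w)$ is $d_0x_a(w^-)$ plus a value of $\tau_a$. That value is computed cheaply, as a sum of products of integers, from the $x_b(w^-w')$ with $b<a$ and $|w'|\leq\ell$. These pairs $(b,w^-w')$ are vertices of the graph.
\end{itemize}
Each dependence either lowers $a$, or keeps $a$ and shortens the word. The graph therefore has depth at most $r(r\ell+1)$. By section \ref{cheap}, all the $x_a(w)$ can be computed cheaply, and hence so can $F'(x)$ and $\partial'=\partial_E+F'\delta G$.

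It remains to choose $T$. Let $L_a$ be the largest length of any $x_a(w)$. A letter \eqref{letter} increases the length of a coordinate only by an additive $\poly(n)\log T$. A value of $\tau_a$ is a sum of $T^{\poly(n)}$ products of $\poly(n)$ integers, which come from the input matrices and from coordinates of lower index. Thus \eqref{len} gives
$$L_a\leq\poly(n)\Big(L+\log T+\max_{b<a}L_b\Big).$$
Since $r\leq2n$, all coordinates, coefficients and outputs have length at most $2^{\poly(n)}(L+\log T)$. This is less than $T$ for a suitable $T=(NL)^{\poly(n)}$, which justifies the initial assumption by induction along the graph. It also gives the stated bound on lengths.
\end{proof}

From now on, $\K$ denotes $\Z$ or $\Z_{(p)}$. The next statement collects the linear algebra that we need.

\begin{proposition}\label{lin}
Let $D$ be a complex of based free abelian groups with $H_i(D\otimes\K)=0$. Suppose that $D_i$, $D_{i+1}$ and $D_{i+2}$ have rank at most $s$, where $s\geq2$, and that the differentials between them have length at most $L$. There are integer matrices
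$$u:D_{i+1}\to\Z^{s_0},\qquad v:D_{i+2}\to\Z^{s_1},\qquad\rho:\Z^{s_1}\to\Z^{s_0},\qquad s_1\leq s_0\leq\rank D_{i+1},$$
of length at most $\poly(s)L$, such that $\rho$ is injective, $u\partial=\rho v$, and $u$ induces an isomorphism
$$H_{i+1}(D)\otimes\K\cong(\coker\rho)\otimes\K.$$
These matrices, and the cyclic decomposition of the cokernel over $\K$ of any integer matrix of size at most $s$ and length at most $L$, can be computed in time $\poly(s,L)$ if $\K=\Z$, and in space $\poly(\log s,\log L,\log p)$ if $\K=\Z_{(p)}$.
\end{proposition}

\begin{proof}
Let $\K=\Z$. Hermite and Smith normal forms are computable in polynomial time \cite{KaBa79}. Given an integer matrix $Z$, complete a maximal independent set of its rows to a nonsingular square matrix $Z_1$ by appending unit rows. Let $Z_1U$ be the lower triangular Hermite form of $Z_1$. Its entries are bounded by $|\det Z_1|$. By Cramer's rule and Hadamard's inequality, the lengths of $U$ and $U^{-1}$ exceed that of $Z$ by at most a factor $\poly(s)$. Moreover $ZU=(Z'\mid0)$, where $Z'$ has independent columns. Applied to $\partial:D_{i+1}\to D_i$, this gives a basis of the cycles and a retraction $u$ onto them. Applied to $u\partial:D_{i+2}\to\Z^{s_0}$, it gives $\rho$ and $v$.

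Let $\K=\Z_{(p)}$. Integer arithmetic, determinants over $\Z[t]$ \cite{Be84}, and ranks over $\Q$ and $\mathbb F_p$ \cite{Mu87} can be computed in space polynomial in $\log p$ and in the logarithm of the size of the data. Maximal independent sets of rows or columns are found by comparing the ranks of initial segments. By hypothesis, the image of $\partial:D_{i+1}\otimes\K\to D_i\otimes\K$ is a direct summand. So a maximal set of columns independent modulo $p$ is a basis of this image. Let $u$ be the projection onto the remaining coordinates. It maps the cycles isomorphically onto $\K^{s_0}$.

We next choose a $\K$-basis of the column module $\mathcal M$ of $u\partial$. Let $Z$ consist of a maximal independent set of rows of $u\partial$. The Cauchy--Binet formula gives
\begin{equation}\label{CB}
\det\big(Z\operatorname{diag}(t,t^2,t^3,\dots)Z^{\mathsf T}\big)=\sum_J(\det Z_J)^2\,t^{\Sigma J},
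\end{equation}
where $J$ indexes the maximal minors and $\Sigma J$ is the sum of its elements. The sets $J$ for which the $p$-adic valuation of $\det Z_J$ takes its least value $\nu$ are the bases of $\mathcal M$, or equivalently of $\mathcal M/p\mathcal M$. Exactly one of them, the greedy basis $J_0$, minimizes $\Sigma J$. So $2\nu$ is the least valuation of a coefficient of \eqref{CB}, and $\Sigma J_0$ is the least degree in which it is attained. A column belongs to $J_0$ exactly when replacing it by zero changes this pair of numbers or makes \eqref{CB} vanish. Let $\rho$ consist of the columns of $u\partial$ in $J_0$, and solve $u\partial=\rho v$ by Cramer's rule. Multiplying $u$ and $v$ by the part of $\det Z_{J_0}$ prime to $p$ clears the denominators.

Finally, for any integer matrix $Z$ and $k\geq0$, let $p^{o(k)}$ be the order of $(\coker Z)\otimes\Z/p^k$. Then $o(k)$ is the number $\nu$ for the matrix $(Z\mid p^k\cdot1)$, so we can compute it. For $k\geq1$ the number of summands $\Z/p^k$ is $2o(k)-o(k-1)-o(k+1)$, and only $k\leq\poly(s)L$ can occur. The free rank is found from the rank of $Z$.
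\end{proof}

\begin{proposition}\label{post}
One can compute $\pi_n(X)\otimes\K$, together with a presented tower $P$ which is equivalent after localization to the $n$-th Postnikov section of $X$. The ranks $R_a$ and the lengths of the presenting matrices are at most $N^{\poly(n)}$. The computation takes time $N^{\poly(n)}$ if $\K=\Z$, and space $\poly(n,\log N,\log p)$ if $\K=\Z_{(p)}$.
\end{proposition}

\begin{proof}
Replace $X$ with its $(n+1)$-skeleton and order its vertices. We proceed in steps $i=2,\dots,n$. At the start of step $i$ we have a presented tower $P$ with $2i-4$ stages, and a table of the values of a simplicial map $\varphi:X\to P$. This map is an isomorphism on $\pi_k\otimes\K$ for $k<i$, and $\pi_k(P)\otimes\K=0$ for $k\geq i$. Initially $P$ is a point.

Let $D$ be the mapping cone of $F'\varphi:C(X)\to(E,\partial')$. Thus $D_k=E_k\oplus C_{k-1}(X)$ and $\partial(e,z)=(\partial'e+F'\varphi z,-\partial z)$. Its homology is $H_*(P,X)$. Both spaces are simply connected, so the relative Hurewicz theorem, applied after localization, gives $H_i(D\otimes\K)=0$ and
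$$H_{i+1}(D)\otimes\K\cong\pi_{i+1}(P,X)\otimes\K\cong\pi_i(X)\otimes\K.$$
Compute $D$ in degrees $i$, $i+1$ and $i+2$ by Proposition \ref{eval}, and then $u,v,\rho$ by Proposition \ref{lin}.

Let $U$ and $V$ be the cochains on $P$ obtained by composing $u$ and $v$ with $F'$. Let $\xi$ and $\eta$ be the restrictions of $u$ and $v$ to the chains of $X$. We have $u\partial=\rho v$, and so $v\partial=0$ because $\rho$ is injective. These two equations say that
$$\partial^*V=0,\qquad\partial^*\eta=\varphi^*V,\qquad\partial^*U=\rho V,\qquad\partial^*\xi=\varphi^*U-\rho\eta.$$
Add a stage with fiber $K(s_1,i+1)$ classified by $V$, and let $y$ be its tautological cochain. Then add a stage with fiber $K(s_0,i)$ classified by the cocycle $U-\rho y$. Both cocycles have the form \eqref{pres}. The new stages have indices $2i-3$ and $2i-2$, so
\begin{equation}\label{conn}
j_a\geq a/2+1,
\end{equation}
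and the result $P^+$ is a presented tower. The cochains $\eta$ and $\xi$ give a lift $\varphi^+:X\to P^+$, whose table is computed by \eqref{lift}.

To check the inductive hypothesis, put $\Pi=\coker\rho$. Reducing the last tautological cochain modulo $\rho$ maps $P^+$ to the principal fibration over $P$ classified by $U\bmod\rho\in Z^{i+1}(P;\Pi)$. After retracting onto alternating forms, the map of fibers corresponds under Dold--Kan to the quasi-isomorphism from the two-term complex $\Z^{s_1}\to\Z^{s_0}$ to $\Pi$. So $P^+\to P$ has fiber of type $(\Pi,i)$. The map
$$\pi_{i+1}(P,X)\to\pi_{i+1}(P,P^+)=\Pi$$
is the Hurewicz map followed by evaluation of the relative cocycle $(U,\xi)\bmod\rho$. By the choice of $u$, it is an isomorphism after tensoring with $\K$. The long exact sequences now show that $\varphi^+$ is an isomorphism on $\pi_k\otimes\K$ for $k\leq i$, and that $\pi_k(P^+)\otimes\K=0$ for $k>i$.

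We next bound the ranks. Put $W=(16n)^{n+1}+N$. We claim that in step $i$ we have $\rank D_{i+1}\leq W^{2i-3}$, so that the same bound holds for $s_0$ and $s_1$. A basis element of $E$ of degree $i+1$ has $t\geq1$ nontrivial tensor factors, of degrees $d_1+\cdots+d_t=i+1$. The $l$-th of these is a tree in a stage added in some step $k_l\leq\min(d_l,i-1)$. There are at most $2^i4^{i+1}(2n)^{i+1}\leq(16n)^{n+1}$ choices of degrees, trees and stages. By induction, there are at most $\prod_lW^{2k_l-3}$ choices of positions within the stages. The exponent of $W$ here is at most $2i-5$ if $t=1$, and at most $2(i+1)-3t\leq2i-4$ if $t\geq2$. Hence
$$\rank D_{i+1}\leq(16n)^{n+1}W^{2i-4}+N\leq W^{2i-3},$$
as claimed. So all the $R_a$, and therefore all ranks of $E$ in degrees $O(n)$, are at most $N^{\poly(n)}$.

By Propositions \ref{eval} and \ref{lin}, each step multiplies the length of the data by at most $N^{\poly(n)}$, with a polynomial independent of the step. After $n-1$ steps the length is still at most $N^{\poly(n)}$. We may therefore use one value $T=N^{\poly(n)}$ throughout. For $\K=\Z$, each step then takes time $N^{\poly(n)}$. For $\K=\Z_{(p)}$, each step computes its data from the previous data in space $\poly(n,\log N,\log p)$. Recomputing bits on demand, the space needed for all the steps is the sum of these bounds. Finally, $\pi_n(X)\otimes\K$ is the cokernel over $\K$ of the last matrix $\rho$.
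\end{proof}

We turn to the lower bound. By a \textit{binomial quadratic algebra} we mean a quotient $A$ of $\Q\langle x_1,\dots,x_g\rangle$, graded by word length, by a given list of relations of the forms $x_\alpha x_\beta$ and $x_\alpha x_\beta-x_\gamma x_\epsilon$.

\begin{proposition}\label{word}
Computing $\dim A_m$, given a binomial quadratic algebra $A$ and $m$ in unary, is PSPACE-hard under polynomial time Turing reductions.
\end{proposition}

\begin{proof}
Fix a deterministic one-tape machine deciding a language in PSPACE. Given an input $w$, let $m\geq2$ be a polynomial bound on the number of cells it uses. Add a start state $q_0$, which occurs only at cell $1$ and is never re-entered. Add polynomially many further states, which overwrite all $m$ cells with $w$ followed by blanks and then start the original machine. We may assume that the head moves at every step, that moves leaving the $m$ cells are omitted, and that there is no move from an accepting state.

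The generators are the triples $(t,s,\varepsilon)$, where $1\leq t\leq m$, $s$ is a tape symbol, and $\varepsilon$ is a state or one of two flags $\mathsf L,\mathsf R$. We omit $(1,s,\mathsf R)$, $(m,s,\mathsf L)$, and $(t,s,q_0)$ for $t>1$. Call a product of two generators \textit{legal} if their positions are $t,t+1$ and their last entries are $\mathsf{LL}$, $\mathsf Lq$, $q\mathsf R$ or $\mathsf{RR}$ for a state $q$. The words of length $m$ whose adjacent pairs are all legal are exactly the configurations of the machine.

Set all illegal products equal to zero. For a move from state $q$ to state $q'$ which replaces $s$ by $s''$, impose the relations
$$(t,s,q)(t+1,s',\mathsf R)=(t,s'',\mathsf L)(t+1,s',q')\quad\text{or}\quad(t,s',\mathsf L)(t+1,s,q)=(t,s',q')(t+1,s'',\mathsf R),$$
according to its direction. Both sides of each relation have the same legal neighbors. So the degree $m$ part of the quotient has as a basis the connected components of the undirected configuration graph. Let $A$ be obtained by also killing every product of two generators that contains an accepting state. Let $A'$ be obtained from $A$ by killing every such product that contains $q_0$.

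Each configuration has at most one successor, so two configurations lie in the same component exactly when their forward orbits meet. Hence all configurations in state $q_0$ lie in one component, and this component contains an accepting configuration exactly when $w$ is accepted. Thus $\dim A_m-\dim A'_m$ is $0$ if $w$ is accepted, and $1$ otherwise.
\end{proof}

Let $Y$ be obtained from a wedge of $k$ two-spheres by attaching $l$ four-cells. The cellular form of its cobar construction \cite{AH56} is a tensor algebra on $k$ generators of degree $1$ and $l$ generators of degree $3$. The differential sends the latter to the quadratic Lie elements represented by the attaching maps. Let $\mathcal H(t)$ be the Hilbert series of the quotient of $\Q\langle\text{generators of degree }1\rangle$ by these elements. A theorem of Lemaire and Roos (\cite{Le74}, \cite{Ro79}; see also \cite{An82}) states that the rational Poincar\'e series $P_{\Omega Y}(t)$ satisfies
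\begin{equation}\label{LR}
P_{\Omega Y}(t)^{-1}=(1+t)\,\mathcal H(t)^{-1}-t\,(1-kt+lt^2).
\end{equation}

\begin{proposition}\label{real}
From a binomial quadratic algebra $A$ one can construct, in polynomial time, a simply connected $4$-dimensional simplicial complex $Y$ such that $\dim A_m$ is computable in polynomial time from the ranks of $\pi_2(Y),\dots,\pi_{m+1}(Y)$.
\end{proposition}

\begin{proof}
Let $\mathfrak g$ be the graded Lie algebra over $\Q$ with generators $x_\alpha,y_\alpha,z_\alpha$ of degree $1$, for $1\leq\alpha\leq g$, and relations
$$[x_\alpha,y_\beta]=0,\qquad[x_\alpha,z_\beta]+[y_\beta,z_\alpha]=0,\qquad\textstyle\sum c_{\alpha\beta}[x_\alpha,z_\beta]=0,$$
with one relation of the last kind for each relation $\sum c_{\alpha\beta}x_\alpha x_\beta$ of $A$. The first family defines the product $\mathfrak g_0$ of the free Lie algebras on the $x_\alpha$ and on the $y_\alpha$. The other two families are linear in the $z_\alpha$, so they present a $U\mathfrak g_0$-module $\mathcal M$. By the universal property, $\mathfrak g$ is the semidirect product of $\mathfrak g_0$ with the free Lie algebra on $\mathcal M$.

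Let $U\mathfrak g_0$ act on $\Q\langle x_1,\dots,x_g\rangle_{\geq1}$ by $x_\alpha\cdot a=x_\alpha a$ and $y_\beta\cdot a=(-1)^{|a|}ax_\beta$. The second family of relations presents this module, with $z_\alpha$ corresponding to $x_\alpha$, since it allows us to eliminate all the $y_\beta$. The third family then generates the ideal of relations of $A$. So $\mathcal M\cong A_{\geq1}$. If $A(t)$ is the Hilbert series of $A$, the Hilbert series of $U\mathfrak g$ is therefore
\begin{equation}\label{HA}
\mathcal H(t)=(1-gt)^{-2}\,(2-A(t))^{-1}.
\end{equation}

Let $Y$ have a $2$-sphere for each generator of $\mathfrak g$ and a $4$-cell for each relation, attached by the corresponding signed sum of at most two Whitehead products. Up to the labels of the spheres, only finitely many attaching maps occur. Fixing a triangulated mapping cone for each of them gives a triangulation of $Y$ in polynomial time. By the Milnor--Moore theorem \cite{MM65}, with $r_k=\rank\pi_{k+1}(Y)$,
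$$P_{\Omega Y}(t)=\prod_{k\text{ odd}}(1+t^k)^{r_k}\prod_{k\text{ even}}(1-t^k)^{-r_k}.$$
This identity, \eqref{LR} and \eqref{HA} determine $A(t)$ modulo $t^{m+1}$ from $r_1,\dots,r_m$, by arithmetic on truncated power series with coefficients of polynomial length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statements (1) and (2) are contained in Proposition \ref{post}. By (2) with $p=2$, the rank of $\pi_n(X)$ can be computed in polynomial space. By Propositions \ref{word} and \ref{real}, computing it is PSPACE-hard for $4$-dimensional complexes. This proves (3).

It remains to treat the loop spaces. Let $P$ be the tower of Proposition \ref{post}. Let $Q\subset P$ consist of the simplices whose first $2k-2$ coordinates vanish and whose other coordinates are alternating. This is a Kan complex with one vertex. After localization, it is equivalent to the $k$-connected cover of the $n$-th Postnikov section of $X$. Since $m+k\leq n$, we have
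$$H_m(\Omega^kQ;\K)\cong H_m(\Omega_0^kX;\K).$$

We use the model of $\Omega Q$ whose $d$-simplices are the $\sigma\in Q_{d+1}$ with trivial last face \cite{May67}. A $j$-cochain $y$ on $\Delta^{d+1}$ which vanishes on the last face is the same as the $(j-1)$-cochain $y(-,d+1)$ on $\Delta^d$. This identification commutes with coboundaries and with the change of coordinates in section \ref{fib}. So $\Omega Q$ is again an iterated principal fibration. Each $j_a$ is lowered by $1$, and each classifying cocycle is the old one evaluated on the same simplices.

Repeat this $k$ times and enlarge the fibers as in section \ref{fib}, pulling the cocycles back along the retractions. The stage with index $a$ in $P$ now has index $a'=a-2k+2$, and by \eqref{conn} its fiber has degree $j_a-k\geq a'/2$. We obtain a tower $\widehat P\simeq\Omega^kQ$, to which Theorem \ref{nil} applies. Its classifying cocycles are those of $P$, precomposed with explicit linear maps which act on each coordinate separately. These maps have the form \eqref{letter}. Add them and the letters of $\widehat P$ to the alphabet in the proof of Proposition \ref{eval}, numbering the coordinates as in $P$. Each twisting term still depends only on coordinates of lower index, so that proof applies unchanged. It computes a complex with ranks and lengths at most $N^{\poly(n)}$ whose $m$-th homology is $H_m(\widehat P)$. The torsion of this group is that of the cokernel of the incoming differential, and its rank is given by the ranks of the two adjacent differentials. Proposition \ref{lin} finishes the computation within the stated bounds.
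\end{proof}

\begin{remark}
Statement (2) is local at $p$ because of Proposition \ref{lin}. Over $\Z$, that step takes greatest common divisors of exponentially long integers, and we do not know how to do this in polynomial space. Statement (3) concerns varying $X$, and we claim no lower bound for the homotopy groups of spheres.
\end{remark}

\end{document}
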